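\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\proofbox}{\hspace*{\fill}\rule{1ex}{1.4ex}}
\newenvironment{proof}{\noindent{\bf Proof}.}{\proofbox\par\smallskip\par}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1}.}{\proofbox\par\smallskip\par}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{Transitive Graphs with a Brownian Mixing Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct arc-transitive expanders, with $N$ vertices and degree $N^{o(1)}$, on which the random walk has no cutoff and not even pre-cutoff. The distance to equilibrium converges to an explicit profile defined by the range of Brownian motion. We obtain the same profile on Cayley graphs of degree $38$ whose relaxation time is $T_{mix}^{4/5+o(1)}$. Thus, on transitive graphs of bounded degree, cutoff can fail even when the product condition holds with a polynomial margin. Peres' conjecture, which assumes both bounded degree and bounded relaxation time, is not settled here.
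\end{abstract}

\section{Introduction}

Let $X$ be a connected regular graph on $N$ vertices. At each step the lazy random walk on $X$ stays where it is with probability $1/2$, and otherwise moves to a uniformly chosen neighbour. We write $P$ for its transition matrix, $\lambda_2$ for the second largest eigenvalue of $P$ and $\pi$ for the uniform distribution. We set
\[
d(n)=\max_x d_{TV}(P^n(x,\cdot),\pi),\quad
T_{mix}(\eps)=\min\{n: d(n)\le\eps\},\quad
T_{rel}=\frac1{1-\lambda_2},
\]
and $T_{mix}=T_{mix}(1/4)$. A sequence of graphs has {\em cutoff} if $T_{mix}(\eps)/T_{mix}(1-\eps)\to1$ for each $\eps\in(0,1/2)$. It has {\em pre-cutoff} if the upper limit of this ratio is bounded uniformly in $\eps$. We call the graphs {\em expanders} if $T_{rel}=O(1)$.

Fountoulakis and Reed \cite{FR} showed that the mixing time of the giant component of a sparse random graph is governed by local obstructions, namely long induced paths (see also \cite{BKW}). Berestycki, Lubetzky, Peres and Sly \cite{BLPS} proved that from a typical vertex these obstructions do not govern the walk, and that there is cutoff at a time of order $\ln N$. It is natural to ask whether the absence of obstructions always forces cutoff. A vertex-transitive graph has no exceptional vertices. The {\em product condition} $T_{rel}=o(T_{mix})$, which is necessary for cutoff, rules out bottlenecks on the scale of the mixing time. Peres conjectured in 2004 that every sequence of vertex-transitive expanders of bounded degree has cutoff; see \cite[Conjecture 1.10]{Alt} and the survey \cite{Sal}.

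Cutoff is known for Ramanujan graphs \cite{LP} and for some other strong expanders \cite{Alt}, and on trees the product condition suffices \cite{BHP}. Without transitivity there are expanders of bounded degree with no cutoff \cite{LS}, and graphs of bounded degree which satisfy the product condition and have no pre-cutoff \cite{HP}. Pak destroyed cutoff in transitive chains by adding a rare jump to equilibrium (see \cite[Chapter 18]{LPW}). Blachar, Hermon and Salez \cite{BHS} recently found abelian Cayley graphs which satisfy the product condition and have no cutoff; their degree is unbounded.

We describe a mechanism which needs neither exceptional vertices nor exceptional edges. Let $\rho$ be the first time at which the range of a standard Brownian motion has length $1$. Let $\rho'$ be an independent copy, and put
\[
\Psi(t)=\p[\rho+\rho'>t].
\]
The variable $\rho$ is finite and unbounded, and it has a density \cite{Imh}. So $\Psi$ is continuous and positive, and decreases from $1$ to $0$. Recall that a graph is {\em arc-transitive} if its automorphisms act transitively on ordered pairs of adjacent vertices. We show:

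\begin{theorem}\label{arc}
There are arc-transitive expanders with $N\to\infty$ vertices and degree at most $\exp((\ln N)^{3/4+o(1)})$, and times $T=(\ln N)^{1/2-o(1)}$, such that
\[
d(\lfloor tT\rfloor)\to\Psi(t)\quad\text{for every }t>0.
\]
\end{theorem}

\begin{theorem}\label{bounded}
There are Cayley graphs of degree $38$, and times $T\to\infty$, such that $T_{rel}=T^{4/5+o(1)}$ and
\[
d(\lfloor tT\rfloor)\to\Psi(t)\quad\text{for every }t>0.
\]
\end{theorem}

In both cases $T_{mix}=\Theta(T)$, and since $\Psi$ never vanishes there is no pre-cutoff. The second theorem has the following consequence.

\begin{corollary}\label{log}
There are Cayley graphs of degree $56$ with $T_{mix}=\Theta(\ln N)$ and $T_{rel}=(\ln N)^{4/5+o(1)}$ which have no pre-cutoff.
\end{corollary}

These results fall short of disproving Peres' conjecture. In Theorem \ref{arc} the degree is unbounded, and in Theorem \ref{bounded} the relaxation time is.

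The construction uses a circular tape of bits. The walk applies random linear maps to the whole tape except for a {\em hole}, which moves diffusively. We shall see that it mixes once the hole has travelled its own length twice. This resembles the lamplighter walk on a cycle \cite{HJ}, but there the position of the lamplighter is a function of the state and gives an eigenvalue close to $1$. We add a few generators which act locally on the tape. They create a spectral gap, yet they spread information too slowly to fill the hole.

We need one result from group theory. Let $a,b$ generate the ring of $u\times u$ matrices over $\F$. For distinct $i,j\in\{1,2,3\}$ let $E_{ij}(r)\in\GL_{3u}(\F)$ be the identity plus the block $r$ in position $(i,j)$. Let $\Sigma(a,b)$ be the list of the $18$ involutions $E_{ij}(r)$ with $r\in\{1,a,b\}$. Its {\em lazy measure} $\nu$ gives mass $1/2$ to the identity and $1/36$ to each of them.

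\begin{lemma}\label{kazhdan}
There is an absolute constant $\gamma\in(0,1)$ with the following property. In every unitary representation of $\GL_{3u}(\F)$ without nonzero invariant vectors, $\nu$ acts with norm at most $1-\gamma$. In particular each vector $\phi$ satisfies $\|\sigma\phi-\phi\|\ge\gamma\|\phi\|$ for some $\sigma\in\Sigma(a,b)$.
\end{lemma}

\begin{proof}
Ershov and Jaikin-Zapirain \cite[Theorem 1.1]{EJ} proved that $\mathrm{EL}_3(R)$ has Kazhdan's property (T) for every finitely generated unital ring $R$. Take $R$ to be the free $\F$-algebra on $a,b$. The relations $[E_{ij}(r),E_{jl}(r')]=E_{il}(rr')$ show that the $18$ elements generate $\mathrm{EL}_3(R)$ and that this group maps onto $\GL_{3u}(\F)$. Hence $\max_\sigma\|\sigma\phi-\phi\|\ge c\|\phi\|$ for an absolute $c>0$. Finally, $\nu$ acts as a positive semidefinite operator, and $\langle\phi-\nu\phi,\phi\rangle=\frac1{72}\sum_\sigma\|\sigma\phi-\phi\|^2$.
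\end{proof}

The idea of obtaining expanders of unbounded rank from $3\times3$ block matrices is Kassabov's \cite{Kas}. We apply the lemma to the regular representation and to the action on nonzero vectors. If $\kappa$ has law $\nu^{*r}$, this gives, for an absolute constant $C_0$,
\begin{align}
d_{TV}(\kappa,\text{uniform})&\le 2^{-u^2} &&\text{if } r\ge C_0u^2,\label{full}\\
\p[\kappa v=v'],\ \p[\kappa^{-\top}v=v']&\le e^{-\gamma r}+2^{1-3u} &&\text{if } v\ne0.\label{spread}
\end{align}
Here $\kappa^{-\top}$ is the inverse transpose.

Section \ref{hole} states two lemmas on products of random matrices and deduces Theorem \ref{arc}. The lemmas are proved in Sections \ref{facts} and \ref{core}. Theorem \ref{bounded} and Corollary \ref{log} are proved in Section \ref{degree}.

\section{The Evolution of the Hole}\label{hole}

Throughout, $m$ is an odd integer tending to infinity, and a.a.s.\ means with probability tending to $1$. We put
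\[
s=6m,\qquad D=\lceil\sqrt{m\ln m}\,\rceil,\qquad L=(m/D)^2\sim m/\ln m .
\]
Let $V=(\F^{\Z_s})^3$ and $G=\GL(V)$. Thus three coordinates sit at each {\em position} of the cycle $\Z_s$. For $A\subseteq\Z_s$, let $V_A$ be the space of vectors supported on the positions in $A$. Let $x$ be the cyclic shift of $\F^{\Z_s}$, and let $\tau\in G$ rotate all positions by $D$.

A matrix $b\in G$ has {\em width} at most $w$ if the entries of $b$ and $b^{-1}$ vanish between positions at distance greater than $w$. Width is subadditive under products. It is unchanged by transposition, and by conjugation with a rotation or reflection of $\Z_s$.

For $h\in\Z$, the {\em hole} $J_h$ is the arc of $m$ positions centred at $h$. Let $K_h\cong\GL_{15m}(\F)$ be the group of matrices which fix $V_{J_h}$ pointwise and preserve $V_{\Z_s\setminus J_h}$. It is closed under transposition. We study products
\begin{equation}\label{product}
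Y=b_0\kappa_1b_1\kappa_2\cdots\kappa_rb_r,\qquad \kappa_i\in K_{h_i},
\end{equation}
where the integers $h_i$ and the matrices $b_i$ are fixed and the $\kappa_i$ are independent. We write $w$ for the sum of the widths of the $b_i$.

Let $\osc$ denote the maximum minus the minimum, and define
\[
\Phi(h_1,\dots,h_r)=\max_u\min\{\osc(h_1,\dots,h_u),\ \osc(h_u,\dots,h_r)\}.
\]
We define $\Phi$ in the same way for a function on an interval. It is $2$-Lipschitz in the supremum norm and does not increase on passing to a subsequence. For Brownian motion $B$, the strong Markov property and scaling give
\begin{equation}\label{brownian}
\p[\Phi(B|_{[0,t]})<a]=\Psi(t/a^2),
\end{equation}
which is continuous in $a>0$.

Call a matrix {\em blank} if there are two arcs $A_0,B_0$ of length $\lceil\sqrt m\,\rceil$ such that all its entries with row position in $A_0$ and column position in $B_0$ vanish. Multiplying by a rotation or reflection preserves this property. More than a quarter of all square matrices over $\F$ are invertible, so the proportion of blank elements in $G$ is at most $4s^22^{-9m}=o(1)$.

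The next two lemmas say that $Y$ becomes uniform when $\Phi$ passes $m$.

\begin{lemma}\label{lower}
Fix $\eta\in(0,1)$ and let $m$ be large. Suppose that $|h_{i+1}-h_i|\le D$ for all $i$, that $w\le\eta m/100$, and that $\Phi(h_1,\dots,h_r)\le(1-\eta)m$. Then every possible value of $Y$ is blank.
\end{lemma}

We call $\kappa_i$ {\em full} if it is uniform on $K_{h_i}$. We call it {\em $R$-spread} if $\p[\kappa_iv=v']$ and $\p[\kappa_i^{-\top}v=v']$ are at most $2^{-R}$ for all $v\notin V_{J_{h_i}}$ and all $v'$.

\begin{lemma}\label{upper}
Let $w\le m/2$ and $\Delta\le m$. Suppose that
\begin{enumerate}
\item every factor $\kappa_i$ which is not full is $R$-spread;
\item if $i<j$ are consecutive indices of full factors, then $\osc(h_i,\dots,h_j)\le\Delta$ and the widths of $b_i,\dots,b_{j-1}$ sum to at most $\Delta$;
\item the subsequence of $(h_i)$ indexed by the full factors has $\Phi>m+2w$.
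\end{enumerate}
Then the total variation distance of $Y$ from the uniform distribution on $G$ is at most $4r2^{36\Delta-R}+O(2^{-3m})$. If all factors are full, the first term may be omitted.
\end{lemma}

These two lemmas are enough for the

\medskip
\begin{proofof}{Theorem \ref{arc}}
Let $\theta\in G$ be the reflection $z\mapsto-z$ of the positions. Let $C\cong\GL_3(\F)$ consist of the matrices which apply the same $3\times3$ matrix at every position of $J_0$ and the identity elsewhere. Put
\[
H=(K_0\times C)\rtimes\langle\theta\rangle,\qquad b=\mathrm{diag}(x,1,1),\qquad g=b\tau\theta .
\]
On each of the three copies of $\Z_s$ the permutation $g$ is a reflection, so $g^2=1$. Also $g\notin H$. Our graph has vertex set $G/H$, and joins $yH$ to $yagH$ for all $y\in G$ and $a\in H$. It is a simple graph on whose arcs $G$ acts transitively.

We have $N=2^{99m^2+O(1)}$. The group $H\cap gHg$ contains the general linear group of the coordinates at distance more than $D+1$ from $J_0$. So the degree $[H:H\cap gHg]$ is $2^{O(mD)}$, as required.

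We next bound the relaxation time. Let $e$ be the projection of $\F^{\Z_s}$ onto one position outside $J_0$. Then $x$ and $e$ generate the ring of $s\times s$ matrices. The group $H$ contains all $E_{ij}(1)$ and $E_{ij}(e)$, as well as the permutations of the three copies of $\Z_s$. Moreover $gE_{12}(1)g=E_{12}(x)$. Hence $\Sigma(x,e)\subseteq HgHgH$.

View a function $\phi$ of mean zero on $G/H$ as an $H$-invariant vector in the right regular representation of $G$. Then $\|\sigma\phi-\phi\|\le2\|g\phi-\phi\|$ for all $\sigma\in\Sigma(x,e)$. By Lemma \ref{kazhdan},
\[
\langle\phi-P\phi,\phi\rangle=\tfrac14\|g\phi-\phi\|^2\ge\tfrac{\gamma^2}{16}\|\phi\|^2 .
\]
So the graphs are expanders.

Let $T=2L$. By time $\lfloor tT\rfloor$ the walk has made some number $r-1=o(m)$ of moves. Its position is the coset of $a_1ga_2g\cdots ga_r$, where the $a_i$ are independent and uniform on $H$. The law of this product is invariant under right multiplication by $H$, so $d(\lfloor tT\rfloor)$ equals its distance from the uniform distribution on $G$.

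Write each $a_i$ as a product of independent uniform elements of $K_0$, $C$ and $\langle\theta\rangle$, and condition on everything except the factors from $K_0$. Moving all occurrences of $\tau$ and $\theta$ to the right, we obtain a product of the form (\ref{product}) times a rotation or reflection. All its factors are full, and each $b_i$ has width at most $1$. The increments $h_{i+1}-h_i$ are $\pm D$, and the factors from $\langle\theta\rangle$ make their signs independent and fair. Taking laziness into account, Donsker's theorem shows that $\Phi(h_1,\dots,h_r)/m$ converges in distribution to $\Phi(B|_{[0,t]})$.

We apply Lemma \ref{lower}, and Lemma \ref{upper} with $\Delta=D$. By (\ref{brownian}), for every fixed $\eta\in(0,1)$,
\[
\Psi\big(t/(1-\eta)^2\big)-o(1)\le d(\lfloor tT\rfloor)\le\Psi\big(t/(1+\eta)^2\big)+o(1).
\]
Letting $\eta\to0$ completes the proof.
\end{proofof}

\section{Some Simple Facts about Matrices}\label{facts}

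\begin{proofof}{Lemma \ref{lower}}
Let $u$ be the first index with $\osc(h_1,\dots,h_u)>(1-\eta)m$, or $u=r$ if there is none. Both $(h_1,\dots,h_u)$ and $(h_u,\dots,h_r)$ have oscillation at most $(1-\eta)m+D$. So the holes of the first list have a common arc $A$ of length at least $\eta m/2$, and the holes of the second list have such an arc $B$.

Choose arcs $A_0,B_0$ of length $\lceil\sqrt m\,\rceil$ whose $w$-neighbourhoods $A_1\subseteq A$ and $B_1\subseteq B$ are disjoint. Write $Y=Y'Y''$, where $Y'$ ends with $\kappa_u$. When we apply $Y''$ to a vector of $V_{B_0}$ one factor at a time, the vector stays in $V_{B_1}$, because each $\kappa_i$ fixes it. In the same way $(Y')^\top V_{A_0}\subseteq V_{A_1}$. As $A_1\cap B_1=\emptyset$, we get $v^\top Yv'=0$ for all $v\in V_{A_0}$ and $v'\in V_{B_0}$.
\end{proofof}

From now on $q=3m$ and $p=15m$ are the dimensions of $Q=V_{J_0}$ and $W=V_{\Z_s\setminus J_0}$. We let a matrix $y$ act on pairs of matrices by $y(A,B)=(yA,y^{-\top}B)$. This action preserves $B^\top A$.

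\begin{lemma}\label{witt}
For each $q\times q$ matrix $M$, the group $\GL_p(\F)$ is transitive on the pairs $(A,B)$ of injective $p\times q$ matrices with $B^\top A=M$.
\end{lemma}

\begin{proof}
The group is transitive on injective matrices, so it is enough to compare pairs $(A,B)$ and $(A',B)$. The map $Az\mapsto A'z$ is an isomorphism from $\operatorname{im}A$ to $\operatorname{im}A'$ which preserves the value of $B^\top$. Extend its restriction to $\operatorname{im}A\cap\ker B^\top$ to an automorphism of $\ker B^\top$. Together these give an automorphism of $\operatorname{im}A+\ker B^\top=\operatorname{im}A'+\ker B^\top$. Extend that by the identity on a complement. The resulting matrix $y$ satisfies $yA=A'$ and $B^\top y=B^\top$.
\end{proof}

\begin{lemma}\label{count}
Let $n\ge5q$. Fix injective $n\times q$ matrices $U,U'$ and a $q\times q$ matrix $M$. Let $(A,B)$ be uniform among the pairs of injective $n\times q$ matrices with $B^\top A=M$. Then $(U^\top A,U'^\top B)$ is within $O(2^{-q})$ of uniform in total variation.
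\end{lemma}

\begin{proof}
Start instead with independent uniform matrices $A,B$, so that $(U^\top A,U'^\top B)$ is exactly uniform, and condition on the value of this pair. The columns of $A$ and $B$ are then independent and uniform on cosets of $\ker U^\top$ and $\ker U'^\top$. The standard pairing between these two kernels has rank at least $n-2q$.

Let $Z$ be a $q\times q$ matrix of rank $j$. Then $\operatorname{tr}(ZB^\top A)$ is a bilinear form of rank at least $j(n-2q)$ plus affine terms. So the conditional mean of $(-1)^{\operatorname{tr}(ZB^\top A)}$ has modulus at most $2^{-j(n-2q)}$. There are at most $2^{2qj}$ matrices $Z$ of rank $j$. By Fourier inversion, the conditional probability that $B^\top A=M$ is
\[
2^{-q^2}\Big(1+O\Big(\sum_{j\ge1}2^{j(4q-n)}\Big)\Big)=2^{-q^2}(1+O(2^{-q})).
\]
Bayes' formula now gives the conclusion, apart from the conditioning on injectivity.

The probability that $\dim\ker A=j$ is at most $2^{j(q-n)}$. Given such an $A$, the probability that $B^\top A=M$ is at most $2^{-q(q-j)}$. Thus, given $B^\top A=M$, the matrix $A$ fails to be injective with probability $O(2^{2q-n})$. The same holds for $B$.
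\end{proof}

Call $c\in G$ {\em transverse} if $Q\cap cQ=Q\cap c^{-\top}Q=\{0\}$. The following lemma is similar in spirit to the gluing lemma for overlapping random unitaries in \cite{SHH}.

\begin{lemma}\label{three}
Let $c,c'$ be transverse and let $\kappa,\kappa',\kappa''$ be independent and uniform on $K_0$. Then $\kappa c\kappa'c'\kappa''$ is within $O(2^{-q})$ of the uniform distribution on $G$.
\end{lemma}

\begin{proof}
Let $\iota:Q\to V$ be the inclusion. The map $y\mapsto y(\iota,\iota)$ identifies $G/K_0$ with the set $\Omega$ of pairs of maps $A,B:Q\to V$ with $B^\top A=1$. So we must show that $\kappa c\kappa'c'(\iota,\iota)$ is nearly uniform on $\Omega$.

Split such maps into their $Q$-parts and $W$-parts, and call a pair {\em generic} if both its $W$-parts are injective. By Lemma \ref{witt}, the $K_0$-orbit of a generic pair in $\Omega$ is determined by its two $Q$-parts. Both laws that we are comparing are $K_0$-invariant. It therefore suffices to show that under each of them, up to an error $O(2^{-q})$, the pair is generic and its $Q$-parts are uniform.

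Take first a uniform pair $(A,B)\in\Omega$. The statement on $Q$-parts is Lemma \ref{count} with $U=U'=\iota$. For $z\ne0$ the vectors $Az$ and $Bz$ are each uniform on $V\setminus\{0\}$. A union bound over $z$ shows that the pair is generic except with probability $O(2^{q-p})$.

Now let $(A,B)=\kappa'c'(\iota,\iota)$. Its $Q$-parts are deterministic. As $c'$ is transverse, its $W$-parts $(A_W,B_W)$ are uniform among the injective pairs with a prescribed value of $B_W^\top A_W$. The $Q$-parts of $c(A,B)$ are translates of $U^\top A_W$ and $U'^\top B_W$, where $U$ and $U'$ are the $W$-parts of $c^\top\iota$ and $c^{-1}\iota$. These are injective since $c$ is transverse, so Lemma \ref{count} applies. For $z\ne0$, each of $cAz$ and $c^{-\top}Bz$ is uniform on a set of $2^p-1$ vectors. Hence $c(A,B)$ is generic except with probability $O(2^{2q-p})$. Applying $\kappa$ changes neither the $Q$-parts nor genericity.
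\end{proof}

\section{Emptying the Hole}\label{core}

To apply Lemma \ref{three} we must show that no vector can follow the hole while it travels its own length. The factors which are not full need some care, since one of them could move a vector from the rear of the hole to its front. We write $Q_i=V_{J_{h_i}}$ and assume the hypotheses of Lemma \ref{upper}.

\begin{claim}\label{nodrag}
Let $i<j$ be consecutive indices of full factors. Put $c=b_i\kappa_{i+1}\cdots\kappa_{j-1}b_{j-1}$ and $c^0=b_i\cdots b_{j-1}$. Except with probability $2^{36\Delta-R}$, every $v\in Q_j$ with $cv\in Q_i$ satisfies $cv=c^0v$.
\end{claim}

\begin{proof}
Define the {\em depth} of a position to be its distance from the complement of $J_{h_j}$. A position of depth greater than $\Delta$ lies in all of $J_{h_i},\dots,J_{h_j}$. Write $v=v'+v''$, where $v'$ is supported at depth at most $2\Delta$ and $v''$ at greater depth. As the factors of $c$ are applied, $v''$ stays at depth greater than $\Delta$. So $cv''=c^0v''\in Q_i$, and we need only consider the at most $2^{12\Delta}$ possible vectors $v'$.

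Fix $v'$ and follow it through $b_{j-1},b_{j-2},\dots$. If it lies in the corresponding hole each time it meets one of the $\kappa_l$, then $cv'=c^0v'$. Otherwise, the first $\kappa_l$ at which this fails is not random, and it is $R$-spread. The remaining factors are invertible and independent of it. So $cv'$ takes each value with probability at most $2^{-R}$.

The $\kappa_l$ only alter positions of depth at most $\Delta$, so $cv'$ is always supported at depth at most $3\Delta$. At most $8\Delta$ such positions belong to $J_{h_i}$. Hence $\p[cv'\in Q_i]\le2^{24\Delta-R}$, and a union bound over $v'$ finishes the proof.
\end{proof}

\begin{claim}\label{sweep}
Let $i=i_0<i_1<\dots<i_e=j$ be consecutive indices of full factors with $\osc(h_{i_0},\dots,h_{i_e})>m+2w$. Let $c=b_i\kappa_{i+1}\cdots\kappa_{j-1}b_{j-1}$. Then
\[
\p[Q_i\cap cQ_j\ne\{0\}]\le r2^{36\Delta-R}+2^{2q+1-p},
\]
and the same bound holds for $c^{-\top}$. If all factors are full, the first term may be omitted.
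\end{claim}

\begin{proof}
Let $c_a$ and $c_a^0$ be the matrices of Claim \ref{nodrag} for the indices $i_{a-1},i_a$. Condition on the factors which are not full, and assume that the conclusion of that claim holds for every $a$. This is automatic when all factors are full.

Fix a nonzero $v\in Q_j$, and define $v_e=v$ and $v_{a-1}=c_av_a$. Suppose that $v_a\in Q_{i_a}$ for all $a$. Then $v_{a-1}=c_a^0v_a$ for all $a$. So a position $z$ in the support of $v_0$ is within distance $w$ of the support of each $v_a$. Thus every $h_{i_a}$ is within $m/2+w$ of $z$ modulo $6m$. Consecutive $h_{i_a}$ differ by at most $\Delta\le m$, so as integers they lie in one interval of length $m+2w$. This contradicts our assumption.

Hence there is a largest $a$ with $v_a\notin Q_{i_a}$. The full factors with index greater than $i_a$ fix the vectors they meet. If $a=0$, then $cv=v_0\notin Q_i$. If $a>0$, then $\kappa_{i_a}v_a$ is uniform on a set of $2^p-1$ vectors, and so $\p[cv\in Q_i]\le2^q/(2^p-1)$. Summing over $v$ gives the bound. Taking inverse transposes of all the factors preserves the hypotheses, which gives the statement for $c^{-\top}$.
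\end{proof}

\begin{proofof}{Lemma \ref{upper}}
By the third hypothesis there are indices $i<j<l$ of full factors such that Claim \ref{sweep} applies both to $(i,j)$ and to $(j,l)$. Condition on all factors other than $\kappa_i,\kappa_j,\kappa_l$. Write each of these three as the conjugate by a rotation of a uniform element of $K_0$. Then $Y=y\,\kappa c\kappa'c'\kappa''\,y'$, where $y,c,c',y'$ are fixed. By Claim \ref{sweep}, both $c$ and $c'$ are transverse except with probability $4r2^{36\Delta-R}+O(2^{-q})$. Now apply Lemma \ref{three}.
\end{proofof}

\section{Graphs of Bounded Degree}\label{degree}

With boundedly many generators it takes order $m^2$ steps to randomise $K_0$. The generators which act inside the hole must therefore take effect much less often than those of $K_0$. We arrange this with a wreath product over a long cycle.

Let $\ell=2\lceil m^2\ln m\rceil$, $k=20\ell$ and $\Gamma=G\wr\Z_k$. An element of $\Gamma$ is a pair $(f,z)$, with {\em lamps} $f:\Z_k\to G$ and a {\em pointer} $z\in\Z_k$.

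The nilpotent shift $y$ along a path and its transpose generate the full matrix ring of that path. Let $\sigma_1,\dots,\sigma_{18}\in G$ be the list $\Sigma(y,y^\top)$ for the path obtained by cutting $\Z_s$ open. Let $\sigma'_1,\dots,\sigma'_{18}\in K_0$ be the same list for the path $\Z_s\setminus J_0$. All $36$ matrices are involutions of width at most $1$. Our Cayley graph is defined by the following $38$ moves, each of which is a right multiplication in $\Gamma$.
\begin{itemize}
\item Multiply $f(z)$ on the right by $\tau$ and then increase $z$ by $1$; or make the inverse move.
\item For one $i\in\{1,\dots,18\}$, multiply $f(z-i\ell)$ on the right by $\sigma_i$.
\item For one $i\in\{1,\dots,18\}$, multiply $f(z-19\ell)$ on the right by $\sigma'_i$.
\end{itemize}
We set $T=38k^2L=\Theta(m^5\ln m)$.

\begin{lemma}\label{gap}
This graph has $T_{rel}=\Theta(k^2)=\Theta(m^4\ln^2m)$.
\end{lemma}

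\begin{proof}
The functions of $z$ alone are the vectors of the right regular representation which are fixed by the normal subgroup $G^{\Z_k}$. On them the spectral gap is $\Theta(k^{-2})$, as for a cycle. Their orthogonal complement is invariant, so let $\phi$ belong to it.

Let $\nu$ be the lazy measure of the $\sigma_i$. Let $\mu$ be the law of $(f,0)$, where the $\tau^{-1}f(j)\tau$ are independent with law $\nu$. The operator $\mu$ is a product of $k$ commuting contractions, one for each lamp. Decompose our space according to which of the $k$ copies of $G$ act trivially. On each summand some copy has no invariant vectors, so $\|\mu\phi\|\le(1-\gamma)\|\phi\|$ by Lemma \ref{kazhdan}. Hence some $(f,0)$ in the support of $\mu$ moves $\phi$ by at least $\gamma\|\phi\|$.

This element is a word of length at most $5k$. Indeed, move the pointer $2k$ steps up from $0$ and then back. For each $j\in\{0,\dots,k-1\}$ with $f(j)=\tau\sigma_i\tau^{-1}$, apply $\sigma_i$ after $j+i\ell$ upward steps, when lamp $j$ has received exactly one factor $\tau$. It follows that some generator moves $\phi$ by at least $\gamma\|\phi\|/5k$. So $\langle\phi-P\phi,\phi\rangle=\Omega(k^{-2})\|\phi\|^2$.
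\end{proof}

At each step, the lazy walk selects one of the $38$ moves and tosses a fair coin to decide whether to make it. We call the step {\em hidden} if the selected move is of the third kind. The {\em skeleton} records which steps are hidden, and everything about the other steps. Given the skeleton, the hidden steps apply independent samples from the lazy measure $\nu'$ of the $\sigma'_i$. In particular, the lamps are conditionally independent.

Start from the identity, and let $Z_n\in\Z$ be the lift of the pointer. Its increments have variance $1/38$. Fix $j\in\{0,\dots,k-1\}$. The net number of factors $\tau$ received by lamp $j$ up to time $n$ is $\lceil(Z_n-j)/k\rceil$.

Call the points of $j+\ell\Z$ the {\em checkpoints} of lamp $j$. An {\em epoch} lasts from an arrival of $Z$ at a checkpoint until its first arrival at a different one, where the next epoch begins. An epoch at a checkpoint congruent to $j+19\ell$ modulo $k$ is a {\em burst}. Its {\em length} is the number of hidden steps made at that checkpoint during the epoch. A burst is {\em long} if its length is at least $C_0(5m)^2$.

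Move all factors $\tau$ to the right. Then lamp $j$ equals a product of the form (\ref{product}) times a rotation. A burst of length $n$ at checkpoint $z$ contributes a factor in $K_h$ whose law is a conjugate of $(\nu')^{*n}$, where
\begin{equation}\label{position}
h=D\lceil(z-j)/k\rceil=Dz/k+O(D).
\end{equation}
The values of $h$ at consecutive bursts differ by at most $D$. Every other epoch contributes the identity or a conjugate of a power of a single $\sigma_i$. This has width at most $1$, however long the epoch lasts.

\begin{lemma}\label{regular}
Fix $t>0$. A.a.s.\ the following hold up to time $tT$, for all lamps simultaneously.
\begin{enumerate}
\item There are at most $m/\sqrt{\ln m}$ epochs.
\item Any $\lceil\ln^3m\rceil$ consecutive completed epochs include a long burst.
\item At most $29$ completed bursts have length at most $m^{0.9}$.
\end{enumerate}
\end{lemma}

\begin{proof}
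During a completed epoch of any lamp, $Z$ passes from one point of $(\ell/2)\Z$ to a different one. The times between such passages are independent and identically distributed, with mean $\Theta(\ell^2)$ and variance $O(\ell^4)$. Since $tT=O(\ell^2m/\ln m)$, Chebyshev's inequality gives the first statement.

For the other two it is now enough to consider the first $m$ epochs and the first $m$ bursts of each lamp, with no time limit. At a checkpoint, a step is hidden with probability $18/38$. With probability $1/(38\ell)$ the pointer instead leaves and reaches another checkpoint without returning. Thus the lengths of the successive bursts of a lamp are independent geometric variables, and each is at most $n$ with probability at most $(n+1)/\ell$. In particular, a burst is long with probability $1-o(1)$.

The successive checkpoints form a simple random walk. So, whatever the past, the next $20$ epochs include a long burst with probability at least $2^{-20}$. The second statement therefore fails with probability at most $km\exp(-\Omega(\ln^3m))=o(1)$. The third fails with probability at most $k(2m^{1.9}/\ell)^{30}\le km^{-3}=o(1)$.
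\end{proof}

\begin{proofof}{Theorem \ref{bounded}}
Lemma \ref{gap} gives $T_{rel}=T^{4/5+o(1)}$. Fix $t>0$ and $\eta\in(0,1/2)$. Let $\Phi^*$ be the value of $\Phi$ for the sequence $(DZ_n/k)_{n\le tT}$. By our choice of $T$ and Donsker's theorem, $\Phi^*/m$ converges in distribution to $\Phi(B|_{[0,t]})$. We condition on a skeleton which satisfies Lemma \ref{regular}.

Suppose first that $\Phi^*\le(1-2\eta)m$. By (\ref{position}) and Lemma \ref{lower}, lamp $0$ is blank at all times up to $tT$. Hence
\[
d(\lfloor tT\rfloor)\ge\Psi\big(t/(1-2\eta)^2\big)-o(1).
\]

Suppose next that $\Phi^*\ge(1+2\eta)m$, and fix a lamp. Multiplying by independent factors cannot increase the distance from the uniform distribution. So we keep only the part of the product from the first long burst to the last completed long burst. By (\ref{full}) we may treat all long bursts as full, at a cost of at most $m2^{-25m^2}$.

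By the third part of Lemma \ref{regular}, there is a $\beta\in\{0.60,0.61,\dots,0.89\}$ such that no completed burst of this lamp has length in $(m^\beta,m^{\beta+0.01}]$. Condition on the values of the bursts of length at most $m^\beta$ and absorb them into the $b_i$. This adds at most $29m^\beta$ to the total width, so $w=o(m)$. By (\ref{spread}), the remaining bursts are $R$-spread with $R=\gamma m^{\beta+0.01}$.

By the second part of Lemma \ref{regular}, there are $O(\ln^3m)$ epochs between consecutive long bursts, before the first, and after the last. During each of these periods $DZ_n/k$ varies by $O(D\ln^3m)=m^{1/2+o(1)}$. So the second hypothesis of Lemma \ref{upper} holds with $\Delta=30m^\beta$. For the same reason, the holes of the long bursts have $\Phi\ge(1+\eta)m$, which gives the third hypothesis.

Since $\Delta=o(R)$, Lemma \ref{upper} shows that the lamp is within $\exp(-\Omega(m^{0.6}))=o(1/k)$ of uniform. By conditional independence, the whole configuration $f$ is within $o(1)$ of uniform on $G^{\Z_k}$, given the skeleton.

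It follows that, without conditioning, the law of $(f,z)$ is within $\p[\Phi^*<(1+2\eta)m]+o(1)$ of the law in which $f$ is replaced by an independent uniform configuration. The pointer itself is within $o(1)$ of uniform because $T/k^2\to\infty$. Hence
\[
d(\lfloor tT\rfloor)\le\Psi\big(t/(1+2\eta)^2\big)+o(1).
\]
We conclude by letting $\eta\to0$.
\end{proofof}

\begin{proofof}{Corollary \ref{log}}
Take the Cartesian product of the graph above with the Cayley graph of $\GL_{3u}(\F)$ generated by $\Sigma(y,y^\top)$, where $u=\lfloor\sqrt{T/(2C_0)}\rfloor$. It has degree $56$ and $\ln N=\Theta(T)$, and its relaxation time is $\Theta(k^2)$.

Let $t\ge1$. By time $2tT$, a.a.s.\ the first coordinate has made at least $tT$ lazy steps and the second at least $T/2$. By Theorem \ref{bounded} and (\ref{full}), the distance from equilibrium is then at most $\Psi(t)+o(1)$. On the other hand, with probability at least $\Psi(t)-o(1)$ lamp $0$ is blank during the first $tT$ steps of the first coordinate. So the distance at time $tT$ is at least $\Psi(t)-o(1)$, for every $t>0$. Thus $T_{mix}=\Theta(T)$, while $\liminf T_{mix}(\eps)/T\to\infty$ as $\eps\to0$.
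\end{proofof}

\section{Concluding Remarks}

In our graphs, mixing is decided by the displacement of the hole. This can be read from the path of the walk, but it does not define a function on the vertices, so it creates no bottleneck. Theorem \ref{arc} shows that no combination of expansion and arc-transitivity excludes this behaviour. Theorem \ref{bounded} shows that for Cayley graphs of bounded degree there is no bound of the form
\[
T_{mix}(\eps)-T_{mix}(1-\eps)\le T_{rel}^{\,a}\,T_{mix}^{1-a+o(1)}
\]
with a fixed $a>0$. For trees such a bound holds with $a=1/2$ \cite{BHP}.

We have not optimised the exponent $4/5$, but we do not expect this construction to go below $1/2$. The hole survives only $O(m)$ applications of the generators that produce the spectral gap, whereas randomising $G$ takes order $m^2$ steps. To reach Peres' conjecture in this way, one would need a group in which these two quantities have the same order. We do not know whether one exists.

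\begin{thebibliography}{99}
\bibitem{Alt} D.J. Altschuler, Long-range expanders: construction and cutoff, arXiv:2609.14945.
\bibitem{BHP} R. Basu, J. Hermon and Y. Peres, Characterization of cutoff for reversible Markov chains, {\em Ann. Probab.} 45 (2017).
\bibitem{BKW} I. Benjamini, G. Kozma and N. Wormald, The mixing time of the giant component of a random graph, {\em Random Structures Algorithms} 45 (2014).
\bibitem{BLPS} N. Berestycki, E. Lubetzky, Y. Peres and A. Sly, Random walks on the random graph, {\em Ann. Probab.} 46 (2018).
\bibitem{BHS} G. Blachar, J. Hermon and J. Salez, Cutoff on abelian groups, arXiv:2611.23180.
\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, {\em Invent. Math.} 179 (2010).
\bibitem{FR} N. Fountoulakis and B.A. Reed, The evolution of the mixing rate of a simple random walk on the giant component of a random graph, {\em Random Structures Algorithms} 33 (2008).
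\bibitem{HJ} O. H\"aggstr\"om and J. Jonasson, Rates of convergence for lamplighter processes, {\em Stochastic Process. Appl.} 67 (1997).
\bibitem{HP} J. Hermon and Y. Peres, On sensitivity of mixing times and cutoff, {\em Electron. J. Probab.} 23 (2018).
\bibitem{Imh} J.-P. Imhof, On the range of Brownian motion and its inverse process, {\em Ann. Probab.} 13 (1985).
\bibitem{Kas} M. Kassabov, Universal lattices and unbounded rank expanders, {\em Invent. Math.} 170 (2007).
\bibitem{LPW} D.A. Levin and Y. Peres, with contributions by E.L. Wilmer, {\em Markov Chains and Mixing Times}, second edition, AMS, 2017.
\bibitem{LP} E. Lubetzky and Y. Peres, Cutoff on all Ramanujan graphs, {\em Geom. Funct. Anal.} 26 (2016).
\bibitem{LS} E. Lubetzky and A. Sly, Explicit expanders with cutoff phenomena, {\em Electron. J. Probab.} 16 (2011).
\bibitem{Sal} J. Salez, Modern aspects of Markov chains: entropy, curvature and the cutoff phenomenon, arXiv:2508.21055.
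\bibitem{SHH} T. Schuster, J. Haferkamp and H.-Y. Huang, Random unitaries in extremely low depth, {\em Science} 389 (2025).
\end{thebibliography}

\end{document}
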